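\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mt}{\widetilde{\mathcal{M}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ls}{\mathfrak{l}}
\newcommand{\rs}{\mathfrak{r}}
\newcommand{\ks}{\mathfrak{n}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Krein's trace theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Krein's spectral shift function (dimension one) and the Pincus principal function (dimension two) have an integrable counterpart in every dimension $d\geq3$, in $\sigma$-finite semifinite von Neumann algebras and with the optimal Schatten exponent. Unlike its two predecessors, this function is an index almost everywhere, even on the essential spectrum. For Hilbert space operators, the functions which occur are exactly the integer-valued integrable functions of compact support.
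\end{abstract}

\maketitle

\section{Introduction}

Krein's theorem~\cite{Krein} says that, for self-adjoint $A$ and $B$ with trace class difference, the trace of $f(A)-f(B)$ equals $\int f'\xi$. It is elementary that some distribution $\xi$ has this property; the theorem is that $\xi$ is an integrable function. The two-dimensional counterpart concerns self-adjoint $X_1,X_2$ with trace class commutator. J.W.~Helton and R.~Howe showed in 1973~\cite{HH1} that the trace of $[f_1(X),f_2(X)]$ is the integral of the Jacobian of $(f_1,f_2)$ against a measure. R.~Carey and J.~Pincus~\cite{CP1,CP2} proved, also in von Neumann algebras, that this measure has a density, the principal function of~\cite{Pincus}. Both $\xi$ and the principal function were built from boundary values of analytic functions. D.~Potapov, F.~Sukochev and D.~Zanin~\cite{PSZ} removed complex analysis from Krein's theorem, but their argument rests on the order of the real line and stays in dimension one.

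The passage to higher dimensions was begun by Helton and Howe in 1975~\cite{HH2}. They replaced the commutator by the antisymmetric sum
$$[x_1,\dots,x_d]=\sum_{\sigma\in\mathfrak{S}_d}\sgn(\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(d)}$$
and computed its trace for pseudodifferential and Toeplitz operators (see~\cite{TWZ} for recent progress). A.~Connes~\cite{Connes} recognised this trace as the top component of a Chern character. His theory gives a functional in each dimension $d$. For odd $d$ it is the trace of $[f_1(A)-f_1(B),\dots,f_d(A)-f_d(B)]$, where $A$ and $B$ are commuting self-adjoint $d$-tuples whose differences lie in the Schatten class $\LL_d$. For even $d$ it is the trace of $[f_1(X),\dots,f_d(X)]$, where $X$ is a self-adjoint $d$-tuple with commutators in $\LL_{d/2}$. The cases $d=1,2$ are those described above. Algebraic arguments show that the functional is a distribution on $\R^d$ applied to the Jacobian of $(f_1,\dots,f_d)$, but they say nothing about the regularity of this distribution. As far as we know, there is no $d\geq3$ for which it has been shown to be a measure.

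We prove that it is an integrable function for every $d\geq3$, in the setting of semifinite algebras used in~\cite{PSZ} (Theorem~\ref{main}). We also identify the function. At almost every $\lambda\in\R^d$ it is an index formed from the operators $\sum_j\gamma_j(X_j-\lambda_j)$, where $\gamma_j$ are the Dirac matrices, although these operators need not be Fredholm. For Hilbert space operators it is therefore integer-valued, which is well known to fail for $d=1$ and $d=2$. Theorem~\ref{typeI} shows that every integer-valued integrable function of compact support occurs, that integrability is lost for any larger Schatten exponent, and that the formula for odd $d\geq3$ admits all Lipschitz functions. We consider bounded operators only. The Toeplitz operators of~\cite{HH2,TWZ} have commutators in $\LL_p$ only for $p>d/2$, so those computations are not special cases of ours.

The proof uses real-variable methods. We regard $\lambda$ as a momentum variable, so that $\sum_j(X_j-\lambda_j)^2$ becomes a magnetic Laplacian with a constant operator-valued vector potential. The diamagnetic inequality~\cite{Simon} and Cwikel's argument~\cite{Cwikel} (see~\cite{LSZ} for an abstract version) then bound the average size of the kernels. Averaging an index over the origin of a Dirac phase is an idea from the theory of the quantum Hall effect~\cite{BES,PLB}, where the coordinates commute. For even $d$ we use the resolvent regularisation of the index with an internal matrix trace, as in~\cite{Callias}; see also~\cite{GS,CGK}. The main difficulty is to show that, in the limit, the regularised index neither concentrates on a null set nor receives a contribution from zero energy resonances.

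\section{Preliminaries}

Throughout, $\M$ is a $\sigma$-finite von Neumann algebra with a faithful normal semifinite trace $\tau$. We may assume that $\M$ acts on a separable Hilbert space: it suffices to pass to the subalgebra generated by the given operators and a sequence of $\tau$-finite projections increasing to $1$. We write $S(\tau)$ for the algebra of $\tau$-measurable operators, $\mu(t;x)$ for the singular value function, and $\LL_p$, $\LL_{p,\infty}$ for the noncommutative Lebesgue and weak Lebesgue spaces (see~\cite{FK}). An operator is $\tau$-compact if $\mu(t;x)\to0$ as $t\to\infty$. The spectral measure of a self-adjoint $x$ is $E_x$. The left support, right support and kernel projection of $x$ are $\ls(x)$, $\rs(x)$ and $\ks(x)=1-\rs(x)$. We use H\"older's inequality freely, as well as the fact that $y_sx$ converges in $\LL_p$ if $x\in\LL_p$, $p<\infty$, and $y_s$ is bounded and strongly convergent. The letter $c$ denotes constants which may change from line to line.

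\begin{lemma}\label{alternative}
Let $x\in S(\tau)$.
\begin{enumerate}[{\rm (a)}]
\item If $\tau(\ls(x))<\infty$, then $xS(\tau)=\ls(x)S(\tau)$.
\item If $x$ is $\tau$-compact, then $\tau(\ks(1+x))=\tau(\ks(1+x^*))<\infty$ and
$$(1+x)S(\tau)=\{w\in S(\tau):\ \ks(1+x^*)w=0\}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The inverse of $|x|$ on its support is affiliated with a corner of finite trace, and so is measurable.

(b) Write $x$ as the sum of an operator of norm less than $1$ and an operator with $\tau$-finite supports. Then $1+x=u(1+y)$, where $u$ is invertible in $\M$ and $y=eye$ for a $\tau$-finite projection $e$. The assertions hold for $1+y$, by (a) applied to $e+y$ and because $\tau(\ls(e+y))=\tau(\rs(e+y))$. They are preserved under multiplication by $u$.
\end{proof}

An element $x\in\M$ which is invertible modulo the $\tau$-compact elements has the Breuer index $\tau(\ks(x))-\tau(\ks(x^*))$. This index is constant along norm continuous paths of such elements and is unchanged under multiplication by invertible elements~\cite[Section~3]{CPRS}.

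\subsection*{Dirac operators}

Fix $d\geq3$ and put $n=d/2$. Let $\gamma_1,\dots,\gamma_d$ be anticommuting self-adjoint unitary matrices of size $2^{\lfloor d/2\rfloor}$. Let $\Mt$ be the algebra of matrices of this size over $\M$. Its trace $\tau\otimes\tr$ is again denoted by $\tau$, and tensor signs are omitted. If $d=2k+1$, we normalise $\gamma_1\cdots\gamma_d=i^k$. If $d$ is even, we set
$$\Gamma=(-i)^n\gamma_1\cdots\gamma_d,\qquad \str(y)=({\rm id}\otimes\tr)(\Gamma y)\in\M,\quad y\in\Mt.$$
The symmetry $\Gamma$ anticommutes with each $\gamma_j$, and $\str$ vanishes on products of fewer than $d$ of the $\gamma_j$. For odd and even $d$ respectively,
\begin{equation}\label{clifford}
\tr(\gamma_{j_1}\cdots\gamma_{j_d})=(2i)^k\sgn(j),\qquad \str(\gamma_{j_1}\cdots\gamma_{j_d})=(2i)^n\sgn(j),
\end{equation}
where $\sgn(j)=0$ if an index is repeated.

For a $d$-tuple $X$ of self-adjoint elements of $\M$ and for $\lambda\in\R^d$, put
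$$Y_j=X_j-\lambda_j,\qquad D=\sum_j\gamma_jY_j,\qquad H=\sum_jY_j^2,\qquad W=\sum_{j<l}\gamma_j\gamma_l[X_j,X_l].$$
We write $D_X(\lambda)$ and $H_X(\lambda)$ when necessary. With $\rho=\sum_j\|X_j\|_\infty$, we have
\begin{equation}\label{basic}
D^2=H+W,\qquad D^2\leq dH,\qquad H\geq(|\lambda|-\rho)_+^2,\qquad D^2\geq(|\lambda|-\rho)_+^2.
\end{equation}

The next lemma is a form of the diamagnetic inequality. It requires no assumption on the commutators.

\begin{lemma}\label{diamagnetic}
For $r>0$ we have $\int_{\R^d}E_{H(\lambda)}[0,r]\,d\lambda\leq e\pi^nr^n$. In particular, $H(\lambda)$ is injective for almost every $\lambda$.
\end{lemma}
\begin{proof}
Let $t=1/r$. We have $e^{-ty^2/m}=\mathbb{E}\,e^{i\zeta y}$, where $\zeta$ is a centred Gaussian variable of variance $2t/m$. Using an independent variable for each factor, we obtain
$$\big(e^{-tY_1^2/m}\cdots e^{-tY_d^2/m}\big)^m=\mathbb{E}\big(e^{-i\langle\lambda,Z\rangle}U\big).$$
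Here $U$ is a random unitary which does not depend on $\lambda$, and $Z$ is a centred Gaussian vector of covariance $2t$. The integral of this expression against $e^{-\varepsilon|\lambda|^2}d\lambda$ has norm at most
$$\mathbb{E}\big((\pi/\varepsilon)^ne^{-|Z|^2/4\varepsilon}\big)=\int_{\R^d}e^{-(t+\varepsilon)|\lambda|^2}d\lambda\leq(\pi/t)^n.$$
Let $m\to\infty$, using the Lie product formula, and then let $\varepsilon\to0$. This gives $\int e^{-tH(\lambda)}d\lambda\leq(\pi/t)^n$. Finally, $E_H[0,r]\leq e\cdot e^{-tH}$.
\end{proof}

\subsection*{Cwikel estimates}

Let $\BB\subset\R^d$ be any ball centred at $0$, and set
$$\N=L_\infty(\BB)\,\bar\otimes\,\Mt,\qquad \T(x)=\int_{\BB}\tau(x(\lambda))\,d\lambda,\qquad \Sm=S(\T).$$
Norms taken with respect to $\T$ are written $\nn{\cdot}$, and those taken with respect to $\tau$ are written $\|\cdot\|$. Elements of $\Mt$ are regarded as constant functions, and $D,H$ as elements of $\N$. Since $H$ is injective, its powers can be cancelled on either side of an equality in $\Sm$. If $x\in H^\alpha\Sm$, then $H^{-\alpha}x$ denotes the unique $y\in\Sm$ with $H^\alpha y=x$, and similarly on the right. Whenever we use this notation, existence is part of the assertion.

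\begin{lemma}\label{cwikel}
Let $H,H'$ correspond to two self-adjoint $d$-tuples. Let $2\leq p<\infty$, $K\in\LL_p(\Mt)$ and $\alpha,\beta\geq0$.
\begin{enumerate}[{\rm (a)}]
\item If $\alpha+\beta>n/p$ and $s>0$, then
$$\nn{(H+s)^{-\alpha}K(H'+s)^{-\beta}}_p\leq c\,s^{n/p-\alpha-\beta}\|K\|_p.$$
\item If $\alpha+\beta=n/p$ and $\alpha,\beta>0$, then $\nn{H^{-\alpha}K(H')^{-\beta}}_{p,\infty}\leq c\|K\|_p$.
\item If $\alpha<n/p$, then $H^{-\alpha}K$ and $KH^{-\alpha}$ belong to $\LL_p(\N)$.
\end{enumerate}
The constants depend only on $d,p,\alpha,\beta$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{block}
\nn{KE_H[0,r]}_p\leq c\,r^{n/p}\|K\|_p.
\end{equation}
For $p=2$ this follows from Lemma~\ref{diamagnetic}, for $p=\infty$ it is trivial, and interpolation gives the rest. Summing~\eqref{block} over dyadic intervals of the spectrum of the bounded operator $H$ proves (c). It also proves (a) when one of the exponents is zero.

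Next we show that
\begin{equation}\label{weak}
\nn{KH^{-n/p}}_{p,\infty}\leq c\|K\|_p,\qquad p>2.
\end{equation}
For $i,j\in\mathbb{Z}$, let $K_i=KE_{|K|}(2^i,2^{i+1}]$, and let $g_j$ be the part of $H^{-n/p}$ with spectrum in $(2^j,2^{j+1}]$. For fixed $i+j$, the operators $K_ig_j$ have orthogonal left supports and orthogonal right supports. Hence $\sum_{i+j\leq m}K_ig_j$ converges strongly and has norm at most $2^{m+3}$. By the case $p=2$ of~\eqref{block},
$$\sum_{i+j>m}\nn{K_ig_j}_2^2\leq c\sum_{i+j>m}2^{j(2-p)}\|K_i\|_2^2\leq c\,2^{m(2-p)}\|K\|_p^p,$$
and these terms are orthogonal in $\LL_2(\N)$. Thus $y=\sum_{i,j}K_ig_j$ is measurable, $yH^{n/p}=K$, and $\T(E_{|y|}(2^{m+4},\infty))\leq c\,2^{-mp}\|K\|_p^p$ for every $m\in\mathbb{Z}$. This is~\eqref{weak}.

If $\alpha,\beta>0$, put $\theta=\alpha/(\alpha+\beta)$. The polar decomposition factors $K$ into elements of $\LL_{p/\theta}$ and $\LL_{p/(1-\theta)}$ whose norms have product $\|K\|_p$. The one-sided estimates and H\"older's inequality now give (a) and (b).
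\end{proof}

\section{Krein's theorem in higher dimensions}

We can now state the main result. For $f=(f_1,\dots,f_d)$, let $J_f=\det(\partial_lf_j)$ be the Jacobian. A polynomial in noncommuting variables is also regarded as a function on $\R^d$.

\begin{theorem}\label{main}
Let $\M$ be a $\sigma$-finite von Neumann algebra with a faithful normal semifinite trace $\tau$, and let $d\geq3$.
\begin{enumerate}[{\rm (a)}]
\item Let $d=2k+1$. Let each of $A$ and $B$ be a $d$-tuple of commuting self-adjoint elements of $\M$, and suppose that $A_j-B_j\in\LL_d$ for all $j$. Put $P_A=E_{D_A(\lambda)}(0,\infty)$, $P_B=E_{D_B(\lambda)}(0,\infty)$ and
$$\xi_+(\lambda)=\tau(P_A\wedge(1-P_B)),\qquad \xi_-(\lambda)=\tau(P_B\wedge(1-P_A)).$$
Then
\begin{equation}\label{oddbound}
\int_{\R^d}(\xi_++\xi_-)\,d\lambda\leq c_d\sum_j\|A_j-B_j\|_d^d,
\end{equation}
and $\xi=\xi_+-\xi_-$ satisfies, for all $f_1,\dots,f_d\in C^\infty(\R^d)$,
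\begin{equation}\label{odd}
\tau\big([f_1(A)-f_1(B),\dots,f_d(A)-f_d(B)]\big)=\frac{d!!}{(\pi i)^k}\int_{\R^d}J_f\,\xi\,d\lambda.
\end{equation}
\item Let $d=2n$. Let $X$ be a $d$-tuple of self-adjoint elements of $\M$ with $[X_j,X_l]\in\LL_n$ for all $j,l$. Put
$$\xi_\pm(\lambda)=\tau\Big(\frac{1\pm\Gamma}{2}\,\ks(D_X(\lambda))\Big).$$
Then
\begin{equation}\label{evenbound}
\int_{\R^d}(\xi_++\xi_-)\,d\lambda\leq c_d\sum_{j<l}\|[X_j,X_l]\|_n^n,
\end{equation}
and $\xi=\xi_+-\xi_-$ satisfies, for all noncommutative polynomials $f_1,\dots,f_d$,
\begin{equation}\label{even}
\tau\big([f_1(X),\dots,f_d(X)]\big)=\frac{n!}{(-2\pi i)^n}\int_{\R^d}J_f\,\xi\,d\lambda.
\end{equation}
\end{enumerate}
In both cases $\xi$ has compact support, and it is the only compactly supported element of $L_1(\R^d)$ satisfying the trace formula.
\end{theorem}

The operator in~\eqref{even} belongs to $\LL_1$ because it is a linear combination of products of $n$ commutators. Uniqueness is immediate, since the choice $f_j(x)=x_j$ for $j\geq2$ gives all moments of $\xi$. Part (a) is proved in Lemmas~\ref{distribution}--\ref{oddfinal}, and part (b) in Lemmas~\ref{total}--\ref{evenfinal}.

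\subsection*{Proof of Theorem~\ref{main} for odd $d$}

In this subsection the assumptions of Theorem~\ref{main}(a) are in force, and $q(f)=f(A)-f(B)$. We begin with the algebraic step, which is due to Connes~\cite{Connes}.

\begin{lemma}\label{distribution}
The map $q:C^\infty(\R^d)\to\LL_d$ is continuous. There is a compactly supported distribution $\ell$ such that $\tau([q(f_1),\dots,q(f_d)])=\ell(J_f)$ for all smooth $f_1,\dots,f_d$.
\end{lemma}
\begin{proof}
Duhamel's formula gives $\|q(e^{i\langle y,\cdot\rangle})\|_d\leq\sum_j|y_j|\,\|A_j-B_j\|_d$. Continuity follows by cutting $f$ off outside a neighbourhood of the joint spectra and using Fourier inversion.

Let $\phi(f_1,\dots,f_d)=\tau(q(f_1)\cdots q(f_d))$ and $m(f)=\frac12(f(A)+f(B))$. Then $q(fg)=m(f)q(g)+q(f)m(g)$. Let $t_j$ be the trace of $q(f_0)\cdots q(f_d)$ with $q(f_j)$ replaced by $m(f_j)$. The Hochschild coboundary of $\phi$ at $(f_0,\dots,f_d)$ equals
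$$\sum_{j=0}^{d-1}(-1)^j(t_j+t_{j+1})-(t_d+t_0)=0.$$
Antisymmetrisation is a well-defined map from the differential forms over a commutative algebra to its Hochschild homology~\cite[Proposition~1.3.12]{Loday}. Since $\phi$ is also invariant under cyclic permutations, which are even, the rule
$$f_1\,df_2\wedge\dots\wedge df_d\longmapsto\tau([q(f_1),\dots,q(f_d)])$$
defines a linear functional on polynomial $(d-1)$-forms. It vanishes on exact forms because $q(1)=0$, and hence on closed forms. Set
$$\ell(\varphi)=\tau([q(\Phi),q(x_2),\dots,q(x_d)]),\qquad \Phi(x)=\int_0^{x_1}\varphi(t,x_2,\dots,x_d)\,dt.$$
This functional is continuous on $C^\infty(\R^d)$. If $\varphi=J_f$, then $f_1\,df_2\wedge\dots\wedge df_d$ and $\Phi\,dx_2\wedge\dots\wedge dx_d$ differ by a closed form. This proves the assertion for polynomials, which are dense in $C^\infty(\R^d)$.
\end{proof}

We have $D_A^2=H_A$. For $s>0$, define commuting elements of $\N$ by
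$$\Lambda_A=(H_A+s)^{1/2},\qquad F_A=D_A\Lambda_A^{-1},\qquad G_A=s^{1/2}\Lambda_A^{-1},$$
and do the same for $B$. Then $F_A^2+G_A^2=1$. Put $V=D_A-D_B\in\LL_d(\Mt)$ and $\Delta_s=F_A-F_B$. By Lemma~\ref{diamagnetic}, as $s\to0$, the operators $G_A,G_B$ tend strongly to $0$, and $\Delta_s$ tends strongly to the difference of symmetries $\Delta_0=\sgn D_A-\sgn D_B$. The next lemma strengthens this convergence.

\begin{lemma}\label{oddlimit}
The following hold as $s\to0$.
\begin{enumerate}[{\rm (a)}]
\item $\Delta_s\to\Delta_0$ in $\LL_{d+2}(\N)$, and $\nn{\Delta_0}_{d,\infty}\leq c_d\|V\|_d$.
\item The operators $G_A^2\Delta_s^d$, $G_B^2\Delta_s^d$ and $\Delta_s^j(G_B^2-G_A^2)\Delta_s^{d-1-j}$, $0\leq j<d$, tend to $0$ in $\LL_1(\N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Substituting $V=\Lambda_AF_A-F_B\Lambda_B$ and using $F^2+G^2=1$, one checks that
$$\Lambda_A\Delta_s+\Delta_s\Lambda_B=V-F_AVF_B+G_AVG_B.$$
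For $x,y>0$ we have $(x+y)^{-1}=\int_{\R}x^{it-1/2}y^{-it-1/2}(2\cosh\pi t)^{-1}dt$. Therefore $\Delta_s=\Delta_s[V]$, where
\begin{gather*}
\Delta_s[K]=\int_{\R}\Lambda_A^{it}\big(Z_s[K]-F_AZ_s[K]F_B+G_AZ_s[K]G_B\big)\Lambda_B^{-it}\,\frac{dt}{2\cosh\pi t},\\
Z_s[K]=(H_A+s)^{-1/4}K(H_B+s)^{-1/4}.
\end{gather*}
Lemma~\ref{cwikel} with $p=d$ gives, uniformly in $s$ and for fixed $0\leq\beta<\alpha\leq\frac12$,
\begin{equation}\label{oddweights}
\nn{\Delta_s[K]}_{d,\infty}\leq c\|K\|_d,\qquad \nn{G_A^\alpha\Delta_s[K]G_B^{-\beta}}_d\leq c\|K\|_d.
\end{equation}
By symmetry, $G_B^\alpha\Delta_sG_A^{-\beta}$ is also bounded in $\LL_d(\N)$. Multiply $j$ such operators, alternating $A$ and $B$ and lowering the exponent from $\alpha$ to $0$ in equal steps. We obtain
\begin{equation}\label{oddchain}
\nn{G_A^\alpha\Delta_s^j}_{d/j}+\nn{G_B^\alpha\Delta_s^j}_{d/j}\leq c\|V\|_d^j,\qquad 0<\alpha\leq\tfrac12,\quad 0\leq j\leq d.
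\end{equation}

Let $e=E_{|V|}(\varepsilon,\infty)$, $V'=eVe$ and $V''=V-V'$. Then $\tau(e)<\infty$, and $\|V''\|_d\to0$ as $\varepsilon\to0$. Since $n>1$, Lemma~\ref{cwikel}(c) shows that $H_A^{-1/2}e$ and $eH_B^{-1/2}$ lie in $\LL_2(\N)$, and that $Z=H_A^{-1/4}V'H_B^{-1/4}$ lies in $\LL_1(\N)$. The operator $Z_s[V']$ is obtained from $Z$ by multiplying on the two sides by the contractions $H^{1/4}(H+s)^{-1/4}$, $H=H_A,H_B$, which tend strongly to $1$.

(a) All bounded factors in the integral for $\Delta_s[V']$ converge strongly together with their adjoints. Hence $\Delta_s[V']$ converges in $\LL_1(\N)$. By~\eqref{oddweights} applied to $V''$, the family $\Delta_s$ is Cauchy in measure. Since $\mu(t;\Delta_s)\leq\min\{2,c\|V\|_d\,t^{-1/d}\}$, dominated convergence shows that it converges in $\LL_{d+2}(\N)$. The limit coincides with the strong limit $\Delta_0$ and obeys the same bound.

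(b) We have
$$G_A^2\Delta_s^d=G_A^2\Delta_s[V']\Delta_s^{d-1}+G_A^{3/2}\big(G_A^{1/2}\Delta_s[V'']G_B^{-1/4}\big)\big(G_B^{1/4}\Delta_s^{d-1}\big).$$
The $\LL_1$-norm of the first term is at most $c\nn{G_AZ}_1$, which tends to $0$. That of the second is at most $c\|V''\|_d\|V\|_d^{d-1}$. Letting $s\to0$ and then $\varepsilon\to0$ settles $G_A^2\Delta_s^d$, and $G_B^2\Delta_s^d$ is symmetric.

The resolvent identity and $H_A-H_B=D_AV+VD_B$ give $G_B^2-G_A^2=\Theta_s[V]$, where
$$\Theta_s[K]=G_A\big(F_AK\Lambda_B^{-1}+\Lambda_A^{-1}KF_B\big)G_B.$$
On the one hand,
$$\nn{\Theta_s[V']}_1\leq\|V\|_\infty\big(\nn{G_Ae}_2\nn{eH_B^{-1/2}}_2+\nn{H_A^{-1/2}e}_2\nn{eG_B}_2\big)\to0.$$
On the other hand, Lemma~\ref{cwikel}(a) bounds $\nn{G_A^{-1/2}\Theta_s[V'']G_B^{-1/2}}_d$ by
$$s^{1/4}\big(\nn{V''(H_B+s)^{-3/4}}_d+\nn{(H_A+s)^{-3/4}V''}_d\big)\leq c\|V''\|_d.$$
By~\eqref{oddchain} with $\alpha=\frac12$, the $\LL_1$-norm of $\Delta_s^j\Theta_s[V'']\Delta_s^{d-1-j}$ is then at most $c\|V''\|_d\|V\|_d^{d-1}$. We conclude as before.
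\end{proof}

It remains to compare the traces of $\Delta_s^d$ and $\Delta_s^{d+2}$. The first is a mollification of $\ell$. The second tends to a multiple of the index of a pair of projections in the sense of~\cite{ASS}.

\begin{lemma}\label{oddfinal}
The estimate~\eqref{oddbound} holds, and $\ell=d!!\,(\pi i)^{-k}\xi$.
\end{lemma}
\begin{proof}
We have $\xi_\pm(\lambda)=\tau(E_{\Delta_0(\lambda)}\{\pm2\})$ almost everywhere. So~\eqref{oddbound} follows from Lemma~\ref{oddlimit}(a), whose constant does not depend on $\BB$. The operator $\Sigma_0=\sgn D_A+\sgn D_B$ anticommutes with $\Delta_0$, and $\Sigma_0^2=4-\Delta_0^2$. Hence $\sgn\Sigma_0$ conjugates $\Delta_0$ to $-\Delta_0$ on the range of $E_{\Delta_0}(-2,2)$, and
$$\tau(\Delta_0(\lambda)^{d+2})=2^{d+2}\xi(\lambda)\quad\text{almost everywhere}.$$

For $s>0$ put $\Sigma_s=F_A+F_B$. Then
$$\Sigma_s^2+\Delta_s^2=4-2G_A^2-2G_B^2,\qquad \Sigma_s\Delta_s+\Delta_s\Sigma_s=2(G_B^2-G_A^2).$$
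For each $\lambda$ we have $\Delta_s(\lambda)\in\LL_d$ by Lemma~\ref{distribution}, so that $2\tau(\Sigma_s^2\Delta_s^d)=\tau(\Sigma_s(\Sigma_s\Delta_s^d+\Delta_s^d\Sigma_s))$. As $d$ is odd, we obtain
\begin{multline*}
4\tau(\Delta_s^d)=\tau(\Delta_s^{d+2})+2\tau\big((G_A^2+G_B^2)\Delta_s^d\big)\\
+\sum_{j=0}^{d-1}(-1)^j\tau\big(\Sigma_s\Delta_s^j(G_B^2-G_A^2)\Delta_s^{d-1-j}\big).
\end{multline*}
By Lemma~\ref{oddlimit}, $\tau(\Delta_s^d)\to2^d\xi$ in $L_1(\BB)$.

The map $x\mapsto x(|x|^2+s)^{-1/2}$ is a diffeomorphism of $\R^d$ onto the unit ball. Its Jacobian $\varphi_s(x)=s(|x|^2+s)^{-n-1}$ therefore has integral $v_d=2^{k+1}\pi^k/d!!$, and $\varphi_s/v_d$ is an approximate identity. By~\eqref{clifford} and Lemma~\ref{distribution},
$$\tau(\Delta_s(\lambda)^d)=(2i)^k\ell(\varphi_s(\cdot-\lambda)).$$
This tends to $(2i)^kv_d\,\ell$ in the sense of distributions. Since $\BB$ is arbitrary, $(2i)^kv_d\,\ell=2^d\xi$, as required.
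\end{proof}

\subsection*{Proof of Theorem~\ref{main} for even $d$}

Now the assumptions of Theorem~\ref{main}(b) are in force, so $n\geq2$ is an integer and $W\in\LL_n(\Mt)$. There is no joint spectral measure, and we work with resolvents instead. For $s>0$ let $R=(D^2+s)^{-1}$ and $R_0=(H+s)^{-1}$. Then
\begin{equation}\label{expansion}
R=\sum_{m<n}(-R_0W)^mR_0+(-R_0W)^nR.
\end{equation}
Put $\Omega_s=s(-R_0W)^nR$. The terms with $m<n$ contain fewer than $d$ Dirac matrices, so $\str(sR)=\str(\Omega_s)\in\LL_1$. The regularised index is the function
$$\omega_s(\lambda)=\tau(\str(sR))=\tau(\Gamma\Omega_s).$$
By~\eqref{basic},
\begin{equation}\label{decay}
|\omega_s(\lambda)|\leq s\|W\|_n^n\big(s+(|\lambda|-\rho)_+^2\big)^{-n-1}.
\end{equation}
We first compute its integral.

\begin{lemma}\label{total}
For every $s>0$,
$$\int_{\R^d}\omega_s\,d\lambda=\frac{(-2\pi i)^n}{n!}\,\tau([X_1,\dots,X_d]).$$
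\end{lemma}
\begin{proof}
We have $\partial_s\str(\Omega_s)=\str(D^2R^2)$. The definition of $\Omega_s$ shows that this derivative exists in $\LL_1\cap\M$ and has norm $O((1+|\lambda|)^{-d-2})$ there, locally uniformly in $s$. We claim that its integral has trace zero.

Put $I_j=\str(\gamma_jDR^2)$. Since $\str(y\gamma_j)=-\str(\gamma_jy)$,
\begin{equation}\label{anomaly}
2\str(D^2R^2)=\str(D\cdot DR^2)+\str(DR^2\cdot D)=\sum_j[X_j,I_j].
\end{equation}
Let $\partial_l=\partial/\partial\lambda_l$. From $\partial_lR=2RY_lR$ and $[\gamma_l,R]=-R[\gamma_l,W]R$ we get
\begin{equation}\label{current}
I_j=\frac12\sum_l\partial_l\str(\gamma_j\gamma_lR)+\sum_l\str\big(\gamma_jR[\gamma_l,W]RY_lR\big).
\end{equation}
Counting Dirac matrices gives $\str(\gamma_j\gamma_lR)=\str(\gamma_j\gamma_l(-R_0W)^{n-1}R)$. In the operator norm this function is $O(|\lambda|^{-d})$, and its derivatives are $O(|\lambda|^{-d-1})$. So the first sum in~\eqref{current} has integral zero.

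In the second sum, $[\gamma_l,W]=2\sum_i\gamma_i[X_l,X_i]$ contains one Dirac matrix and one commutator. Expand the three resolvents by~\eqref{expansion}. A term with $m\leq n-2$ factors $W$ contains no $R$ and at most $2m+2<d$ Dirac matrices, so $\str$ annihilates it. Every other term has at least $n$ factors from $\LL_n\cap\Mt$ and at least $n+2$ resolvents. Its norm in $\LL_1\cap\Mt$ is $O((1+|\lambda|)^{-d-3})$. Consequently $\int I_j\,d\lambda$ converges in the operator norm and belongs to $\LL_1$. Its commutator with $X_j$ has trace zero, and the claim follows from~\eqref{anomaly}.

Thus $\int\omega_s$ does not depend on $s$. Substitute $\lambda=s^{1/2}y$ and let $s\to\infty$. Both $sR$ and $sR_0$ tend in norm to $(1+|y|^2)^{-1}$. By~\eqref{decay} and dominated convergence,
$$\int_{\R^d}\omega_s\,d\lambda=(-1)^n\tau(\str W^n)\int_{\R^d}\frac{dy}{(1+|y|^2)^{n+1}}=\frac{(-\pi)^n}{n!}\,\tau(\str W^n).$$
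Finally, $\str W^n=(2i)^n[X_1,\dots,X_d]$ by~\eqref{clifford}.
\end{proof}

To pass to the limit $s\to0$, we change the norm on the domain of $D$. Let $\BB$ have radius at least $\rho+2$. Since $H=\sum_jY_j^2$ is injective, there are $U_j\in\N$, commuting with the Dirac matrices, such that $Y_j=U_jH^{1/2}$ and $\sum_jU_j^*U_j=1$. Put $F=\sum_j\gamma_jU_j$. Then
$$D=FH^{1/2}=H^{1/2}F^*,\qquad F^*F=1+C,\qquad C=H^{-1/2}WH^{-1/2}.$$
By Lemma~\ref{cwikel}(b), $\nn{C}_{n,\infty}\leq c_d\|W\|_n$. Set
$$P=\ks(D)=\ks(F^*),\qquad Q=\ks(F)=\ks(1+C).$$
As $FH^{1/2}P=0$, we have $\ls(H^{1/2}P)\leq Q$. Therefore
\begin{equation}\label{clr}
\T(P)\leq\T(Q)\leq c_d\|W\|_n^n.
\end{equation}
Since $P(\lambda)=0$ for $|\lambda|>\rho$, this proves~\eqref{evenbound} and shows that $\xi$ has compact support.

The projection $Q-\ls(H^{1/2}P)$ describes the resonances, that is, the solutions of $D\psi=0$ of finite energy which do not lie in the Hilbert space. The next two lemmas show that there are none. The first gains half of the required regularity, by the two-norm argument of Krein and Lax (see~\cite{Lax}).

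\begin{lemma}\label{regularity}
If $u\in\Sm$ and $(1+C)u\in H^{1/4}\Sm$, then $u\in H^{1/4}\Sm$.
\end{lemma}
\begin{proof}
By Lemma~\ref{cwikel}(b), the operator $C'=H^{-3/4}WH^{-1/4}$ is $\T$-compact. It satisfies
$$CH^{1/4}=H^{1/4}C',\qquad (C')^*H^{1/4}=H^{1/4}C.$$
Let $Q'=\ks(1+C')$ and $Q''=\ks(1+(C')^*)$. These relations give
$$\ls(H^{1/4}Q')\leq Q,\qquad \ls(H^{1/4}Q)\leq Q'',$$
so that $\T(Q')\leq\T(Q)\leq\T(Q'')$. By Lemma~\ref{alternative}(b) the outer traces are equal and finite. Hence both inequalities between projections are equalities. In particular, $Q\in H^{1/4}\Sm$ by Lemma~\ref{alternative}(a).

Suppose that $(1+C)u=H^{1/4}w$. Then $QH^{1/4}w=0$, and so $Q''w=0$. By Lemma~\ref{alternative}(b), $w=(1+C')v$ for some $v\in\Sm$. Then $(1+C)(u-H^{1/4}v)=0$, whence $u-H^{1/4}v\in Q\Sm\subset H^{1/4}\Sm$.
\end{proof}

The other half comes from duality, and uses the fact that $D$ is of first order.

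\begin{lemma}\label{noresonance}
We have $Q=\ls(H^{1/2}P)$. In particular, $\T(Q)=\T(P)$.
\end{lemma}
\begin{proof}
It suffices to show that $\T(Q)\leq\T(P)$. By~\eqref{basic}, $\pm D\leq|D|\leq d^{1/2}H^{1/2}$. So $D=H^{1/4}F_0H^{1/4}$ for a self-adjoint $F_0\in\N$, and $FH^{1/4}=H^{1/4}F_0$. By Lemma~\ref{regularity}, $Q=H^{1/4}z$ with $z\in\Sm$. From $FQ=0$ we get $F_0z=0$.

Let $e\in\M$ be a $\tau$-finite projection. Since $\frac34<\frac n2$, Lemma~\ref{cwikel}(c) gives $e\in H^{3/4}\Sm$. Put $x_e=H^{-1/2}e$. The projection $\hat e=e\vee\bigvee_j\ls(X_je)$ is also $\tau$-finite, and $Y_je=\hat eY_je$. Hence
\begin{equation}\label{hat}
De=\hat eDe\in H^{3/4}\Sm,\qquad U_j^*e=x_{\hat e}Y_je.
\end{equation}

Let $y=\ks(Pe)\in\N$. We claim that $Qx_ey=0$. Since $QF^*=0$, Lemma~\ref{alternative}(b) gives $u\in\Sm$ with $(1+C)u=F^*ey$. Then $F^*(ey-Fu)=0$, so $ey-Fu=P(ey-Fu)=0$. Moreover $H^{1/2}F^*ey=Dey$, so $F^*ey\in H^{1/4}\Sm$ by~\eqref{hat}. By Lemma~\ref{regularity}, $u=H^{1/4}v$ with $v\in\Sm$. Now
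$$H^{1/2}x_ey=ey=FH^{1/4}v=H^{1/4}F_0v,$$
and therefore $Qx_ey=z^*H^{1/4}x_ey=z^*F_0v=0$.

The claim says that $\rs(Qx_e)\leq\rs(Pe)$, and thus $\T(\ls(Qx_e))\leq\T(P)$. If $e\leq e'$, then $x_e=x_{e'}e$. So the projections $\ls(Qx_e)$ form an increasing net, whose supremum $Q_1\leq Q$ has trace at most $\T(P)$. The projection $Q_2=Q-Q_1$ satisfies $Q_2x_e=0$ for every $e$. By~\eqref{hat}, $Q_2U_j^*e=0$ for every $e$, so $Q_2U_j^*=0$. Hence $Q_2=Q_2\sum_jU_j^*U_j=0$.
\end{proof}

We can now remove the regularisation.

\begin{lemma}\label{evenlimit}
As $s\to0$, we have $\Omega_s\to P$ in $\LL_1(\N)$ and $\omega_s\to\xi$ in $L_1(\R^d)$.
\end{lemma}
\begin{proof}
By~\eqref{decay}, the integral of $|\omega_s|$ outside $\BB$ is $O(s)$. So the second assertion follows from the first. Put $G=s^{1/2}R_0^{1/2}$, $C_s[K]=R_0^{1/2}KR_0^{1/2}$ and $C_s=C_s[W]$. Then $G\to0$ strongly, $1+C_s$ is positive and invertible, and
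\begin{equation}\label{omega}
sR=G(1+C_s)^{-1}G,\qquad \Omega_s=sR-\sum_{m<n}G(-C_s)^mG.
\end{equation}
Lemma~\ref{cwikel}(a) gives $\nn{G^\alpha C_s[K]G^{-\beta}}_n\leq c\|K\|_n$ for $0\leq\beta<\alpha\leq1$. As in~\eqref{oddchain}, it follows that
\begin{equation}\label{evenchain}
\nn{GC_s^m}_{n/m}\leq c\|W\|_n^m,\qquad 0\leq m\leq n.
\end{equation}
Since $\T(P)<\infty$, we have $GP\to0$ in $\LL_p(\N)$ for $1\leq p<\infty$. Also $sRP=P$. Thus~\eqref{omega} and~\eqref{evenchain} imply
\begin{equation}\label{corner}
\nn{P\Omega_sP-P}_1\to0.
\end{equation}

Next, let $h$ be a Borel function such that $h(x)$ and $xh(x)$ are bounded. We claim that
\begin{equation}\label{small}
\nn{GC_s^nh(C_s)G}_1\to0.
\end{equation}
Let $e=E_{|W|}(\varepsilon,\infty)$, $W'=eWe$ and $W''=W-W'$. The operator in~\eqref{small} equals
$$GC_s[W']\cdot C_sh(C_s)\cdot C_s^{n-2}G+GC_s[W'']\cdot h(C_s)\cdot C_s^{n-1}G.$$
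By~\eqref{evenchain}, its $\LL_1$-norm is at most $c\nn{GC_s[W']}_{n/2}+c\|W''\|_n$, with $c$ independent of $s$ and $\varepsilon$. By Lemma~\ref{cwikel}(c),
$$\nn{GC_s[W']}_{n/2}\leq s^{1/4}\nn{H^{-3/4}e}_n\,\|W\|_\infty\,\nn{eH^{-1/2}}_n\to0.$$
Letting $s\to0$ and then $\varepsilon\to0$ proves~\eqref{small}.

Fix $0<\delta<\frac12$ and put
$$e_s=E_{C_s}(-1,-1+\delta),\qquad \Pi_s=G(1+C_s)^{-1}e_sG,\qquad Q_\delta=E_C[-1,-1+\delta).$$
For $x>-1$ we can write
$$\frac1{1+x}-\sum_{m<n}(-x)^m=\frac{\chi_{(-1,-1+\delta)}(x)}{1+x}+x^nh(x),$$
where $h$ is bounded and $h(x)=(-1)^n(1+x)^{-1}$ for $x\geq-1+\delta$. Hence $\nn{\Omega_s-\Pi_s}_1\to0$ by~\eqref{small}.

We have $C_s=\theta C\theta$ with the contraction $\theta=H^{1/2}R_0^{1/2}$. Therefore $C_s\geq-1+\delta-\theta Q_\delta\theta$. It follows that $e_s\wedge\ks(Q_\delta\theta)=0$, and so $\T(e_s)\leq\T(Q_\delta)$. Since $0\leq\Pi_s\leq sR\leq1$, we obtain
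$$\T(\Pi_s)\leq\T(e_s)\leq\T(Q_\delta)=:\T(P)+\eta_\delta.$$
By Lemma~\ref{noresonance}, $\eta_\delta\to0$ as $\delta\to0$. By~\eqref{corner}, $P\Pi_sP\to P$ in $\LL_1(\N)$. Hence $\limsup_{s\to0}\T((1-P)\Pi_s(1-P))\leq\eta_\delta$. Estimating the off-diagonal corners of the positive operator $\Pi_s$ by the Cauchy--Schwarz inequality, we arrive at
$$\limsup_{s\to0}\nn{\Omega_s-P}_1\leq\eta_\delta+2(\eta_\delta\T(P))^{1/2}.$$
It remains to let $\delta\to0$.
\end{proof}

Lemmas~\ref{total} and~\ref{evenlimit} prove~\eqref{even} for the coordinate functions:
\begin{equation}\label{volume}
\tau([X_1,\dots,X_d])=\frac{n!}{(-2\pi i)^n}\int_{\R^d}\xi\,d\lambda.
\end{equation}
The last step deduces the general case from the stability of the index under a change of variables.

\begin{lemma}\label{evenfinal}
The formula~\eqref{even} holds for all noncommutative polynomials.
\end{lemma}
\begin{proof}
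For almost every $\lambda$, the operator $C(\lambda)$ is $\tau$-compact and $\tau(P(\lambda))<\infty$. So $F(\lambda)$ is unitary modulo $\tau$-compact operators. It anticommutes with $\Gamma$. Let $F_+(\lambda)$ be its block acting from $\{\Gamma=1\}$ to $\{\Gamma=-1\}$, which is a square matrix over $\M$. As $H$ commutes with $\Gamma$, Lemma~\ref{noresonance} shows that the kernel of $F_+(\lambda)$ has trace $\xi_+(\lambda)$. The kernel of its adjoint has trace $\xi_-(\lambda)$. Thus $\xi(\lambda)$ is the Breuer index of $F_+(\lambda)$ almost everywhere.

By multilinearity, we may assume that the polynomials $f_j$ are self-adjoint. For $\varepsilon\in\R^d$ put
$$X_j'=X_j+\varepsilon_jf_j(X),\qquad \Phi_j(\lambda)=\lambda_j+\varepsilon_jf_j(\lambda).$$
The tuple $X'$ also has commutators in $\LL_n$. We mark the objects attached to it by a prime. Telescoping each monomial gives $f_j(X)-f_j(\lambda)=\sum_la_{jl}(\lambda)Y_l$, where the $a_{jl}$ are polynomials in $\lambda$ with coefficients in $\M$. Hence
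$$X_j'-\Phi_j(\lambda)=\Big(U_j(\lambda)+\varepsilon_j\sum_la_{jl}(\lambda)U_l(\lambda)\Big)H(\lambda)^{1/2}.$$
If $|\varepsilon|$ is small enough, then for almost every $\lambda\in\BB$ we have
$$\tfrac12H(\lambda)\leq H'(\Phi(\lambda))\leq2H(\lambda),\qquad D'(\Phi(\lambda))=(F(\lambda)+Z(\lambda))H(\lambda)^{1/2},$$
where $Z(\lambda)$ anticommutes with $\Gamma$ and $\|Z(\lambda)\|_\infty\leq\frac12$. The first relation gives $H(\lambda)^{1/2}=L(\lambda)H'(\Phi(\lambda))^{1/2}$ with $L(\lambda)$ invertible in $\M$. Therefore
$$F'(\Phi(\lambda))=(F(\lambda)+Z(\lambda))L(\lambda).$$
The path $F(\lambda)+tZ(\lambda)$, $0\leq t\leq1$, is invertible modulo $\tau$-compact operators. So $F'_+(\Phi(\lambda))$ and $F_+(\lambda)$ have the same index.

For small $|\varepsilon|$, the map $\Phi$ is an orientation preserving diffeomorphism of $\BB$ onto a set containing $\{|\lambda|\leq\rho+1\}$, and $\xi'$ vanishes outside the latter ball. Thus $\xi'\circ\Phi=\xi$ almost everywhere on $\BB$. Applying~\eqref{volume} to $X'$ and changing variables, we get
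$$\tau\big([X_1+\varepsilon_1f_1(X),\dots,X_d+\varepsilon_df_d(X)]\big)=\frac{n!}{(-2\pi i)^n}\int_{\R^d}\det(\delta_{jl}+\varepsilon_j\partial_lf_j)\,\xi\,d\lambda.$$
Both sides are polynomials in $\varepsilon$. Comparing the coefficients of $\varepsilon_1\cdots\varepsilon_d$ gives~\eqref{even}.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\subsection*{The case of Hilbert space operators}

Krein's formula fails for general Lipschitz functions, since $f(A)-f(B)$ need not be trace class~\cite{Farf}. This obstruction disappears for $d\geq3$. We can also describe exactly which functions $\xi$ occur.

\begin{theorem}\label{typeI}
Let $d\geq3$, and let $\M$ be the algebra of all bounded operators on a separable infinite dimensional Hilbert space, with the standard trace.
\begin{enumerate}[{\rm (a)}]
\item For odd $d$, the formula~\eqref{odd} holds for all Lipschitz functions $f_1,\dots,f_d$.
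\item A function $\xi$ on $\R^d$ arises in Theorem~\ref{main} if and only if it is integrable, compactly supported and integer-valued, up to a null set. The operators can be chosen so that the right hand side of~\eqref{oddbound} or~\eqref{evenbound} is at most $c'_d\|\xi\|_1$.
\item If the exponent $d$ in Theorem~\ref{main}(a), or $n$ in Theorem~\ref{main}(b), is replaced by any larger one, then $\xi_+-\xi_-$ need not be integrable.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) We use the estimate $\|f(A)-f(B)\|_p\leq c_{d,p}\|\nabla f\|_\infty\sum_j\|A_j-B_j\|_p$, valid for Lipschitz $f$, commuting self-adjoint tuples and $1<p<\infty$~\cite{KPSS,CMPS}. Let $f^{(m)}$ be mollifications of $f$. Then $q(f^{(m)})$ is bounded in $\LL_d$ and tends to $q(f)$ in the operator norm, hence weakly in $\LL_d$. Also $\nabla f^{(m)}\to\nabla f$ boundedly and almost everywhere. The left hand side of~\eqref{odd} is weakly continuous in each $q(f_j)$ separately, and $\xi$ is integrable. So we may pass to the limit in one function at a time.

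(b) Necessity is contained in Theorem~\ref{main}, because $\xi_\pm$ are dimensions of subspaces. For sufficiency we start from the standard Fredholm module of the unit sphere in $\R^d$. Let $F$ be the sign of its spin Dirac operator, which is invertible, and let $x_j$ be the coordinate multipliers. The commutators $[F,x_j]$ are pseudodifferential operators of order $-1$ in dimension $d-1$, so they belong to $\LL_d$. For even $d$, let $X_j$ be the compression of $x_j$ to $\{F=1\}$; then $[X_j,X_l]\in\LL_{d/2}$. For odd $d$, let $U$ be the block of $F$ acting from positive to negative spinors, and put $A_j=x_j$, $B_j=U^*x_jU$.

In both cases, for $|\lambda|\neq1$, the number $\xi(\lambda)$ is, up to a fixed sign, the index pairing of the Dirac class with the $K$-theory class defined by $x\mapsto\sum_j\gamma_j(x_j-\lambda_j)$. In reduced $K$-theory this class is the Bott generator if $|\lambda|<1$, and is zero if $|\lambda|>1$. By the Atiyah--Singer theorem (see~\cite{BD} for its Toeplitz form), $\xi$ is the indicator of the unit ball, up to sign. Changing the sign of the first operator in each tuple reverses this sign, by the trace formula. After dilation and translation we obtain $\pm\chi_{\mathcal{O}}$ for any ball $\mathcal{O}$, and the right hand side of~\eqref{oddbound} or~\eqref{evenbound} is a constant multiple of the volume of $\mathcal{O}$.

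Now let $\xi$ be integer-valued and integrable, with support in an open ball $\mathcal{O}_0$. Apply Vitali's covering theorem to the sets $\{\pm\xi\geq m\}$, $m\geq1$. This gives a finite signed sum $\xi_1$ of indicators of balls in $\mathcal{O}_0$, of total volume at most $2\|\xi\|_1$, with $\|\xi-\xi_1\|_1\leq\frac12\|\xi\|_1$. Iterating, we write $\xi=\sum_m\pm\chi_{\mathcal{O}_m}$ with total volume at most $4\|\xi\|_1$. The direct sum of the corresponding tuples has the required properties, since $\xi_+$ and $\xi_-$ are additive under direct sums.

(c) Take the direct sum of the tuples which give the indicators of the balls $\{|\lambda|<m^{-1/d}\}$, $m\geq1$. For odd $d$ the differences lie in $\LL_p$ for all $p>d$. For even $d$ the commutators lie in $\LL_p$ for all $p>n$. However, $\xi_+(\lambda)-\xi_-(\lambda)=\lfloor|\lambda|^{-d}\rfloor$ almost everywhere.
\end{proof}

\begin{remark}
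The formula~\eqref{even} extends to Schwartz functions $f(x)=\int\hat f(y)e^{i\langle y,x\rangle}dy$, with $f(X)=\int\hat f(y)e^{i\langle y,X\rangle}dy$. Indeed, the commutator of two monomials in $X$ of degrees $l$ and $m$ has $\LL_n$-norm at most $c^{l+m}$. Summing power series therefore gives~\eqref{even} for exponentials. By Duhamel's formula, $\|[e^{i\langle y,X\rangle},e^{i\langle z,X\rangle}]\|_n\leq c|y||z|$, so the result can be integrated against $\hat f_1,\dots,\hat f_d$.
\end{remark}

\end{document}
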